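# On the boundary quench in critical open XXZ chains: conserved charges, Euler limit and exact spin current

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the half-infinite XXZ chain with anisotropy $\Delta=\cos(\pi m/\ell)$, prepared in equilibrium with a longitudinal boundary field. This field is suddenly changed into an arbitrary non-longitudinal one, so that the magnetisation is no longer conserved. Starting from the Heisenberg dynamics, we compute the steady spin current emitted by the boundary and the magnetisation profile at large distance and time. The result is a Landauer formula of Fendley–Ludwig–Saleur type, with an explicit spin-flip probability. It holds at every root of unity, temperature and magnetisation, and its proof assumes neither the string hypothesis nor local equilibrium. For polarised and infinite temperature states the current is a single elementary integral. For almost every boundary field, this integral is discontinuous in the anisotropy at every root of unity.

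## 1 Introduction

The open XXZ chain is integrable for arbitrary boundary fields [1], and its equilibrium properties have been studied at length. For non-longitudinal fields, the spectrum is accessible through functional relations, the Vertex-IRF transformation or Separation of Variables [2–4]. Multiple integral representations are known for various correlation functions [5, 6].

Much less is known about the dynamics after a boundary quench, in which one boundary field is suddenly changed. Overlaps between the old and new eigenstates were computed for longitudinal fields in [7]. Niccoli and Terras [8] recently obtained determinant formulas for the quench from a special longitudinal boundary condition to a general one, as a first step towards the time evolution. To complete this programme one would have to sum over the whole spectrum, and then take the limits of large size and large time.

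The critical chain with a transverse boundary field is a lattice version of the boundary sine-Gordon model [9]. For that field theory, Fendley, Ludwig and Saleur [10] computed the steady current from a rate equation for the Bethe quasiparticles. Boulat [11] extended their computation to rational couplings, where the charge is carried by two special strings, and Rylands and Calabrese [12] treated integrable impurities within generalised hydrodynamics [13, 14]. The same theory predicts a discontinuous dependence on $\Delta$ for the melting of a domain wall [15]. These works assume the kinetic description, whose microscopic derivation is a separate problem (see [16] for the Calogero model).

In the present paper we solve the lattice problem directly, without overlaps. Let $\Delta=\cos\gamma$ with $\gamma=\pi m/\ell$, and let the boundary term after the quench be $h\sigma_1^x+h_z\sigma_1^z$ with $h>0$. Define $\xi=\psi+i\chi$, with $\psi\ge0$ and $|\chi|<\pi/2$, and the function $T$ by
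$$h\cosh\xi=\sin\gamma+ih_z,\qquad T(\nu)=\frac{\sinh^2 2\ell\nu}{(\cosh2\ell\nu+\cosh2\ell\psi)(\cosh2\ell\nu+\cos2\ell\chi)}.\tag{1.1}$$
We prove (Theorem 6.1) that the net number of spins turned down per unit time converges, in mean square, to
$$\mathcal I=\int_{v(\nu)>0}T(\nu)\,\rho(\nu)\,v(\nu)\,d\nu .\tag{1.2}$$
Here $\rho$ is a spectral density of magnetisation and $v$ is a velocity. Both are equilibrium data of the initial state and do not depend on the new field. We also obtain the magnetisation along every ray $x/t$. We are not aware of an earlier derivation of (1.1)–(1.2), even a heuristic one, for $\Delta\neq0$.

The conserved charges that we use are known. They are the higher spin charges, the charges of Prosen and Ilievski [17], and the semicyclic charges [18]; see [19] for a review and [20] for their relation to strings. Their organisation follows the Takahashi–Suzuki construction [21, 22]. We also borrow the height variables of generalised hydrodynamics [23] and the idea of the div-curl lemma [24]. Our main tool is the degeneration of a unitary Lax operator into a direct sum of two. It forces a linear relation between three charges, and the same relation between their fluxes. This replaces the assumption of local equilibrium.

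Section 2 introduces the model and the Lax operators. Section 3 constructs the charges and their fluxes, and Section 4 describes their reflection at the boundary. In Section 5 we take the Euler limit. The current and the profile are computed in Section 6, and Section 7 contains our conclusion.

## 2 The open XXZ chain and its Lax operators

### 2.1 The boundary quench

Let $0<m<\ell$ be coprime and $\gamma=\pi m/\ell$. The Hamiltonian is
$$H=\sum_{j\ge1}H_{j,j+1}+b_1,\qquad H_{j,j+1}=\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\cos\gamma\,(\sigma^z_j\sigma^z_{j+1}-1),\tag{2.1}$$
with $b=h\sigma^x+h_z\sigma^z$. Every real non-longitudinal field has this form, with $h>0$, after a rotation about the $z$-axis. The Hamiltonian $H^0$ before the quench has $h=0$ and any real longitudinal field. We write $O(t)$ and $O^0(t)$ for the two Heisenberg evolutions.

We assume that the initial state $\omega$ has the following properties.

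- **(H1)** It is invariant under the evolution by $H^0$ and under rotations about the $z$-axis.
- **(H2)** For each local operator $O$, the average of its translates by $2,4,\dots,2R$ converges in mean square, as $R\to\infty$, to a number $\bar\omega(O)$.

These hold for the Gibbs states $e^{-\beta H^0+\mu\sum\sigma^z_j}$, for all real $\beta$ and $\mu$, by [25]. They also hold for the fully polarised states.

We use the following conventions. Traces are normalised. Intervals $[x,y)$ have odd endpoints. The symbol $O(1)$ denotes an operator whose norm is bounded independently of positions and times. The constant $c$ is large enough that, by the Lieb–Robinson bound [26], evolution over a time $s\ge1$ enlarges supports by less than $cs$, up to exponentially small errors. Lengths such as $cs$ are rounded to even integers.

### 2.2 Lax operators

Let the auxiliary space $V$ have basis $|\theta\rangle$, $\theta\in\theta_0+\gamma\mathbb Z$. We also write $\theta$ for the corresponding diagonal operator, and we set $Z|\theta\rangle=|\theta-\gamma\rangle$. As a matrix in the spin space, the Lax operator is
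$$L(u,w)=\frac1{\sqrt{\mathsf d}}\begin{pmatrix}\sin(u-\theta)&E\\F&\sin(w+\theta)\end{pmatrix},\qquad E=\sin\theta\,Z^{-1},\quad F=\sin(u-w-\theta)\,Z,\tag{2.2}$$
with $\mathsf d=\sin u\,\sin(w-\gamma)$. Its inverse is $\pm L(\gamma-w,\gamma-u)$. With $L'=(\partial_u+\partial_w)L$, it satisfies the Sutherland relation
$$[H_{x,x+1},L_xL_{x+1}]=2\sin\gamma\,(L_xL'_{x+1}-L'_xL_{x+1}).\tag{2.3}$$
The tensor product of two modules is given by the product of their Lax operators at the same site, and also satisfies (2.3). The monodromy matrix is $M[x,y)=L_x\cdots L_{y-1}$.

If $u-w\equiv(n-1)\gamma$ modulo $\pi$, truncation to $\theta=0,\dots,(n-1)\gamma$ gives the evaluation module of dimension $n$. Up to a change of basis, shifts of $u$ or $w$ by $\pi$ multiply $L$ by $\pm1$ or $\pm\sigma^z$. Such factors change none of the charges and fluxes below, and we ignore them. We need three standard facts.

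**(R)** [27] For evaluation modules of dimensions $n_1,n_2$, the two orders of the tensor product are intertwined by a matrix $\check R$. It depends only on the difference of the spectral parameters, is normalised on the highest weight vector, and equals $1$ for identical modules. It is analytic and invertible unless $u_1-w_2+\gamma$ or $u_2-w_1+\gamma$ is congruent to $k\gamma$, with $\max(n_1,n_2)<k<n_1+n_2$.

**(T)** [28] Write $[p,p']$ for the evaluation module with $u=p$, $w=p'+\gamma$. Let $p_1-p_2\equiv p_3-p_4\equiv n'\gamma$ and $p_1-p_3\equiv n\gamma$, with $0<n'<n$. For generic $\gamma$, the product of $[p_1,p_3]$ and $[p_2,p_4]$, in either order, has a submodule and a quotient which are $[p_1,p_2]\otimes[p_3,p_4]$ and $[p_1,p_4]\otimes[p_2,p_3]$, in some order. By taking a limit of the submodule, the same holds at our $\gamma$ at the level of composition factors.

**(K)** [1, 29] Let $\mathcal N=LbL^{-1}+2\sin\gamma\,L'L^{-1}$. On each evaluation module, the fused reflection matrix satisfies
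$$K\,\mathcal N(u,w)=\mathcal N(\gamma-w,\gamma-u)\,K.\tag{2.4}$$
This is the derivative of the reflection equation at the point where the spin-$\frac12$ K-matrix is the identity. The matrix $K$ is the restriction to symmetric tensors of a product of spin-$\frac12$ R- and K-matrices. It is therefore analytic in $u$ and $\gamma$, invertible outside a discrete set of $u$, and diagonal if $h=0$. For a product of two modules one takes $K\check RK$.

### 2.3 Unitary families and their degenerations

For $|\varepsilon|<\pi$ we set
$$u=\tfrac\pi2+\tfrac\varepsilon2+i\nu,\qquad w=\tfrac\pi2-\tfrac\varepsilon2+\gamma+i\nu,\qquad 2\mathsf d=\cosh2\nu+\cos\varepsilon.\tag{2.5}$$
Then $L'=-i\partial_\nu L$, and the reflection in (2.4) is $\nu\to-\nu$.

For real $\nu$, $L$ is a direct sum of phases and of $2\times2$ blocks of determinant one, one block for each link $(\theta-\gamma,\theta)$. The diagonal entries of a block are complex conjugate, and its off-diagonal entries have product $-\sin\theta\sin(\theta-\varepsilon)/\mathsf d$. If $\sin\theta\sin(\theta-\varepsilon)>0$ on all links, a diagonal change of basis independent of $\nu$ thus makes $L$ unitary.

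We run Euclid's algorithm from the two vectors $(1,\gamma)$ and $(1,\gamma-\pi)$. At each step we have vectors $(n',\varepsilon')$ and $(n'',\varepsilon'')$ with $\varepsilon'\varepsilon''<0$ and $|\varepsilon'|\le|\varepsilon''|$. We replace the second one by
$$(n,\varepsilon_n)=(n'+n'',\ \varepsilon'+\varepsilon''),\qquad\text{and we set}\quad\kappa_n=|\varepsilon'|/2 .$$
The last step produces $(\ell,0)$ from two vectors $(\ell_\pm,\pm\pi/\ell)$. At each step the two vectors form a basis of the lattice $\{(k,k\gamma-j\pi)\}$. Hence $n$ and $n'$ are coprime, and no $k\gamma$ with $0<k<n$ lies strictly between $\varepsilon'$ and $\varepsilon''$ modulo $\pi$. In other words,
$$\sin k\gamma\,\sin(k\gamma-\varepsilon)>0\qquad\text{for }0<k<n\text{ and }\varepsilon\text{ strictly between }\varepsilon'\text{ and }\varepsilon''.\tag{2.6}$$

We use three kinds of families.

- $W_n(\nu)$ is the evaluation module of dimension $n$ with $\varepsilon=\varepsilon_n$. It is unitary for real $\nu$, by (2.6). The two initial vectors give trivial modules $W_1$.
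- $P_n(\nu,\kappa)=W_n(\nu+i\kappa)\otimes W_n(\nu-i\kappa)$, for $n<\ell$, with $|\kappa|<\kappa_n$ if $n\ge2$.
- $C_g(\nu,\varepsilon)$, for $|\varepsilon|<\pi/\ell$, is the module of dimension $\ell$ with $Z^\ell=\zeta$ (see [30]). Either $|\zeta|=1$, $\theta_0=\frac12(\varepsilon-\frac\pi\ell)$ and $g=(1,\zeta)/\sqrt2$, or $\theta_0=0$, $\zeta\to0$ and $g=(1,0)$.

The family $C_g$ is unitary. For $|\zeta|=1$, the change of basis is consistent around the cycle because $\theta\mapsto\varepsilon-\theta$ permutes the values of $\theta$ modulo $\pi$. For odd $m$, $L$ exchanges the spaces $Z^\ell=\pm\zeta$, which is why our intervals have even length.

**Lemma 2.1.** *The family $P_n$ is unitary in a basis independent of $\nu$. In unitary bases, the $\nu$-derivatives of all these Lax operators are bounded uniformly in $\nu,\kappa,\varepsilon$. The following limits hold, together with their $\nu$-derivatives.*

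*(i) For $2\le n<\ell$, along a sequence $\kappa\to\kappa_n$, $P_n$ tends to $S_1\oplus S_2$, where*
$$S_1=P_{n'}(\nu,\varepsilon_n/2),\qquad S_2=W_{n+n'}(\nu)\otimes W_{n-n'}(\nu).$$

*(ii) As $\varepsilon\to\pm\pi/\ell$, $C_g$ tends to $S_1\oplus S_2$, where $S_1=W_{\ell_-}(\nu)$ and $S_2=W_{\ell_+}(\nu)$.*

*Proof.* The Lax operator of $W_n$ satisfies $L(\nu)^\dagger=L(\bar\nu)^{-1}$. Hence that of $P_n$ satisfies $L^\dagger\check RL=\check R$. The matrix $\check R^\dagger$ is also a normalised intertwiner. It equals $\check R$ for generic nearby $\gamma$ by uniqueness, and so at our $\gamma$ by continuity. By (R), $\check R$ is invertible for $|\kappa|<\kappa_n$, and it equals $1$ at $\kappa=0$. It is therefore positive, which proves unitarity.

Up to its normalising factor, $L$ is a Laurent polynomial in $e^\nu$ of fixed degree. Unitarity bounds its coefficients. This gives the uniform bounds, and a convergent subsequence as $\kappa\to\kappa_n$.

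The limit is unitary, hence semisimple, so it is determined by the traces of products of its entries. We identify it by (T), with
$$p_{1,4}=\tfrac\pi2\pm\tfrac12(\varepsilon_n+\varepsilon')+i\nu,\qquad p_{2,3}=\tfrac\pi2\pm\tfrac12\varepsilon''+i\nu.$$
The module $S_2$ is unitary because $n+n'$ is the next number produced by the algorithm. The module $S_1$ is unitary because, for $n'\ge2$, one has $|\varepsilon_n|<|\varepsilon''|\le2\kappa_{n'}$. This proves (i).

In (ii), the amplitudes $\sqrt{\sin\theta\sin(\theta-\varepsilon)}$ of the links $\theta\equiv0$ and $\theta\equiv\varepsilon$ vanish in the limit. The two remaining segments are $W_{\ell_\pm}$. ∎

## 3 Conserved charges and their fluxes

### 3.1 Charges

By a *charge* we mean a family of spin operators $X[x,y)$, supported on $[x,y)$ and covariant under even translations, such that
$$X[x,z)=X[x,y)+X[y,z)+O(1).\tag{3.1}$$
No decay of a density is required. By (3.1), $X[x,y)/(y-x)$ is approximated in norm by averages of translates of a local operator. Any two such quotients therefore commute asymptotically.

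For a family of Lax operators we set $\mathcal X=-iM^{-1}\partial_\nu M$. If $\mathcal X=X+O(1)$ with $X$ acting trivially on $V$, the Leibniz rule shows that $X$ is a charge.

**Proposition 3.1.** *For $W_n(\nu)$ one has $\mathcal X=X_n(\nu)+O(1)$ and $M\mathcal XM^{-1}=X_n(\nu)+O(1)$, where $X_n=\operatorname{tr}_V\mathcal X$ is analytic in $\nu$. This holds for real $\nu$, and for $|\operatorname{Im}\nu|<\kappa_n$ if $n<\ell$. For $P_n$ and $S_2$, the charge is the sum of the charges of the two factors.*

*Proof.* Differentiating the relation $\check RM_1(\nu)M_2(\nu')=M_1(\nu')M_2(\nu)\check R$ at $\nu=\nu'$ gives
$$M_1^{-1}\partial M_1-\partial M_2\,M_2^{-1}=M_2\,\partial\check R\,M_2^{-1}-M_1^{-1}\,\partial\check R\,M_1 .$$
The right side is bounded for real $\nu$. For complex $\nu$, conjugation by $M^{\pm1}$ on $\operatorname{End}W_n$ is the restriction, to one tensor factor, of conjugation by the monodromy of $P_n$. It is thus bounded as well. Taking partial traces proves the first assertions.

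For a product, the derivative of the last factor gives its own $\mathcal X$. Any other factor can be brought to the last position by $\check R$, provided $\check R$ is invertible. For $S_2$ this follows from (R), since $u_1-w_2+\gamma=u_2-w_1+\gamma\equiv n\gamma$ and $n<\ell$. ∎

To treat $C_g$, we replace $\gamma$ by $\gamma+\alpha/\ell$ and consider the evaluation module of dimension $\ell+1$ with parameters $(u+\frac\alpha2,u-\frac\alpha2)$. Let $\mathcal L$ be its Lax operator, with $\sqrt{\mathsf d}$ replaced by $\sin u$, and let $\mathcal M$ be its monodromy. At $\alpha=0$, for $0\le k\le\ell$,
$$\mathcal L_{kk}=\cos k\gamma-\sin k\gamma\,\cot u\;\sigma^z,\qquad \mathcal L_{k,k\mp1}=\pm\frac{\sin k\gamma}{\sin u}\,\sigma^\pm .$$
We call the indices $0$ and $\ell$ *extreme*. At $\alpha=0$, the extreme rows of $\mathcal M$ are those of the identity matrix. We define a $2\times2$ matrix of spin operators by
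$$Y^{ab}(u)=\partial_\alpha\mathcal M_{ab}\big|_{\alpha=0},\qquad a,b\in\{0,\ell\}.$$
Its diagonal entries are the charges of [17], and its off-diagonal entries are the semicyclic ones. We write $\operatorname{Re}Y=\frac12(Y+Y^\dagger)$, where $(Y^\dagger)^{ab}=(Y^{ba})^\dagger$, and $Y^z=\frac12(Y^{00}-Y^{\ell\ell})$.

**Proposition 3.2.** *Let $u=\frac\pi2+\frac\varepsilon2+i\nu$ with $|\varepsilon|<\pi/\ell$, and let $\alpha=0$.*

*(i) All entries of $\mathcal M$ are $O(1)$, uniformly in $\nu$. So are the entries $\partial_\alpha\mathcal M_{aj}$ with $a$ extreme and $j$ not extreme.*

*(ii) For $C_g$, with $\mathcal X^\varepsilon=-iM^{-1}\partial_\varepsilon M$, one has $\mathcal X+2i\mathcal X^\varepsilon=2\langle g|Y(u)|g\rangle+O(1)$. In particular, the charge of $C_g$ is $2\langle g|\operatorname{Re}Y|g\rangle$.*

*(iii) For $\varepsilon=0$, one has $\operatorname{Re}(Y^{00}+Y^{\ell\ell})=X_\ell(\nu)+O(1)$, $\operatorname{Re}Y^z=O(1)$, and*
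$$\Big\|Y^z[x,y)+\tfrac i2\tanh\nu\sum_{x\le j<y}\sigma_j^z\Big\|\le Ce^{-|\nu|}(y-x).$$

*Proof.* The addition formulas give
$$L^{-1}\partial_uL=\frac{\cot u}2\sigma^z+\frac{\sigma^-Z}{\sin u},\qquad L^{-1}(\partial_u+\partial_\theta)L=-\frac{\cot u}2\sigma^z+\frac{\sigma^+Z^{-1}}{\sin u}.\tag{3.2}$$
Thus $\partial_\theta L=-L\Gamma$, where $\Gamma$ is the difference of the two right sides and $\Gamma^2=-1$. Since $Z^k$ shifts $\theta$ by $k\gamma$, we get $Z^kL=L(\cos k\gamma-\Gamma\sin k\gamma)Z^k$. This reads $L^{-1}Z^kL=\sum_j\mathcal L_{kj}Z^j$, and by iteration
$$M^{-1}Z^kM=\sum_{j=0}^\ell\mathcal M_{kj}(u)\,Z^j .\tag{3.3}$$
This identity and the first one in (3.2) persist for $\theta_0=0$, $\zeta\to0$. The left side of (3.3) is bounded for $C_g$. Taking $\zeta=\pm1$ bounds every $\mathcal M_{kj}$.

Let $\widehat{\mathcal M}=\mathcal L_{y-1}\cdots\mathcal L_x$. Transposition of $\mathcal L$ exchanges the coefficients of $E$ and $F$, so that for real $\alpha$
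$$\mathcal M(\bar u)^\dagger=D\,\widehat{\mathcal M}(u)\,D^{-1},\qquad D=\operatorname{diag}(D_k),\quad D_k=\prod_{j<k}\frac{F_{j,j+1}}{E_{j+1,j}}.\tag{3.4}$$
Here $D_0=1$, $D_\ell=\pm1$, and the other $D_k$ are of order $\alpha$. Hence $\partial_\alpha\widehat{\mathcal M}_{aj}$ is proportional to $\mathcal M_{ja}(\bar u)^\dagger$. Reversing the order of the sites completes the proof of (i).

The right sides of (3.2) equal $\sum_j\partial_\alpha\mathcal L_{0j}Z^j$ and $(-1)^mZ^{-\ell}\sum_j\partial_\alpha\mathcal L_{\ell j}Z^j$. Summing over the sites with (3.3), and using (i), we get
$$M^{-1}\partial_uM=Y^{00}+\zeta Y^{0\ell}+O(1),\qquad M^{-1}(\partial_u+\partial_\theta)M=\zeta^{-1}Y^{\ell0}+Y^{\ell\ell}+O(1).$$
The operator $-i\partial_\nu+2\partial_\varepsilon$ equals $2\partial_u+\partial_\theta$ if $|\zeta|=1$, and $2\partial_u$ if $\zeta=0$. The change to a unitary basis adds only $O(1)$. This proves (ii).

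For $\zeta=\varepsilon=0$, $C_g$ is $W_\ell$. Spin reversal preserves $W_\ell$ and exchanges $Y^{00}$ and $Y^{\ell\ell}$. This gives the first two statements of (iii). The last one follows from (i), because
$$Y^{00}=\sum_j\Big[\frac{\cot u}2\,\sigma_j^z+\frac{\sigma_j^-}{\sin u}\,(\mathcal L_{j+1}\cdots\mathcal L_{y-1})_{10}\Big].\qquad∎$$

### 3.2 Fluxes

A *flux* for a charge $X$ is a covariant family $J_x(s)$, $s\ge1$, supported within distance $cs$ of $x$, such that on the two-sided chain
$$X[x,y)(s)-X[x,y)=J_x(s)-J_y(s)+O(1).\tag{3.5}$$
On the half-line, (3.5) then holds for $x>cs$. Taking $x$ far from $y$ and a partial trace shows that $X$ and $\operatorname{tr}J$ determine $J$ up to $O(1)$.

For a unitary family we define
$$\mathbf H_x=H-G_x,\qquad G_x=H_{x-1,x}-L_xH_{x-1,x}L_x^{-1}-2\sin\gamma\,L_x'L_x^{-1},$$
where on the half-line $H_{0,1}$ means $b_1$. The operator $G_x$ is self-adjoint, and (2.3) is equivalent to $\mathbf H_xL_x=L_x\mathbf H_{x+1}$. Let $\partial$ be $\partial_\nu$, or also $\partial_\varepsilon$ in the case of $C_g$, and put
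$$\mathcal J_x^z(s)=M[x,z)^{-1}\int_0^se^{ir\mathbf H_x}\,\partial\mathbf H_x\,e^{-ir\mathbf H_x}\,dr\;M[x,z).$$
Differentiating $\mathbf H_xM=M\mathbf H_y$ and integrating in time gives
$$\mathcal J_y^y(s)-\mathcal J_x^y(s)=e^{is\mathbf H_y}\mathcal X[x,y)e^{-is\mathbf H_y}-\mathcal X[x,y).\tag{3.6}$$

**Proposition 3.3.** *For $\nu\ne0$, the charges of $W_n$, $P_n$, $S_2$ and $C_g$ have fluxes such that $\mathcal J_y^z(s)=-J_y(s)+O(1)$ for $z\ge y+cs$. The trace of $J$ vanishes for $C_g$, and is odd in $\nu$ in the other cases.*

*Proof.* We first examine the channel by which the auxiliary space crosses up spins. Its Kraus operators are $L_{\uparrow\uparrow}$ and $L_{\downarrow\uparrow}$.

In the highest weight cases, $L_{\downarrow\uparrow}$ moves towards the highest weight vector. The operator $L_{\uparrow\uparrow}$ preserves weights and is triangular. By (2.6), its eigenvalues have modulus less than one, except on the highest weight vector. Every state therefore relaxes exponentially to this vector. The same holds for $L^{-1}$.

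For $|\zeta|=1$ and $\nu\neq0$, $L_{\uparrow\uparrow}^2$ has simple spectrum and $L_{\uparrow\uparrow}L_{\downarrow\uparrow}$ is a weighted cyclic shift, so the two-site channel is irreducible. In all cases, the Cesàro means of the dual channel send every auxiliary operator to a scalar.

Now conjugate (3.6) by $M[y,z)$ and replace $\mathcal X$ by $X$. We obtain
$$\mathcal J_y^z-\mathcal J_x^z=X[x,y)(s)-X[x,y)+O(1).\tag{3.7}$$
Here $\mathbf H_z$ has been replaced by $H$, by the Lieb–Robinson bound. The error is uniform in $x$, as one sees by writing $X[x,y)$ as the sum of the bounded terms $X[x,k+2)-X[x,k)$.

Take the expectation of (3.7) in the all-up state of the sites to the left of $y-cs$. This changes $\mathcal J_y^z$ by $O(1)$. It turns $\mathcal J_x^z$ into an operator whose Cesàro mean over $x\to-\infty$ is a scalar, up to $O(1)$. Hence $\mathcal J_y^z$ acts trivially on $V$, up to $O(1)$. We define $J_y$ by localising $-\operatorname{tr}_V\mathcal J_y^{y+cs}$, and (3.7) becomes (3.5).

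Finally, $\operatorname{tr}J=-2s\sin\gamma\;\partial\operatorname{tr}(L^{-1}L')$. The determinant of $L$ is constant for $C_g$. It equals $\pm\sin u/\sin(w-\gamma)$ for $W_n$, so that $\operatorname{tr}(L^{-1}L')$ is even in $\nu$. ∎

By Proposition 3.2 (ii), all entries of $Y$ are therefore charges with traceless fluxes.

### 3.3 A positivity property

The next result plays the role of the positivity of the density of Bethe states.

**Proposition 3.4.** *In each case of Lemma 2.1 there is a sign, independent of $\nu$, such that $\pm(X_{S_2}-X_{S_1})\ge-o(R)$ on intervals of length $R\to\infty$.*

*Proof.* Consider $P_n$ at $\kappa=\kappa_n$, in the original basis and with $\nu$ complex. The submodule $S$ given by (T) has dimension $n'^2$ or $n^2-n'^2$, which is not divisible by $n$. Hence some operator $O\otimes1$ does not preserve $S$. Refining $0\subset S\subset V$ to a composition series, we find a factor of $S$ and a factor of $V/S$ between which $O\otimes1$ induces a non-zero map $O_0$.

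The map induced by $M(O\otimes1)M^{-1}$ is $M_bO_0M_a^{-1}$, where $M_a$ and $M_b$ are monodromies of irreducible summands of the two different $S_i$. It is bounded, uniformly in $R$, for real $\nu$. It is also bounded on the line where $W_n(\nu+i\kappa_n)$ is unitary, since $M(O\otimes1)M^{-1}$ involves only this factor. By the Phragmén–Lindelöf principle, it is uniformly bounded between the two lines.

In case (ii) we argue in the same way with $M^{-1}ZM$, for $\zeta=0$ and $u-w=\frac\pi\ell-\gamma$. The operator $Z$ does not preserve the submodule $\theta\ge\ell_+\gamma$. The second line is $\operatorname{Re}u=\frac\pi2$, where the bound comes from (3.3).

For real $\nu$ and $z$, integration of $\partial_\nu M=iM\mathcal X$ gives
$$M_a(\nu+z/R)=M_a(\nu)\,e^{izX_a(\nu)/R}+o(1),$$
and likewise for $M_b$. Both sides are analytic and locally bounded in $z$, so Vitali's theorem extends this to complex $z$. The operators $X_a/R$ and $X_b/R$ commute asymptotically. It follows that $\limsup_R\|e^{iz(X_b-X_a)/R}\|$ is bounded for $z$ in a half-plane, which proves the claim. ∎

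## 4 Reflection of the charges at the boundary

We say that a charge $\Lambda$ with flux $J$ is *conserved by the boundary* if, on the half-line,
$$\Lambda[1,y)(s)-\Lambda[1,y)+J_y(s)=O(1)\qquad\text{for }y>cs.\tag{4.1}$$

**Lemma 4.1.** *Let $\operatorname{tr}J=0$ and $\Lambda_y=\Lambda[1,y)+O(1)$, with $\|[H,\Lambda_y]\|$ polynomially bounded in $y$. Suppose that the compression of $[H,\Lambda_y]$ to the states with all spins up beyond $y/2$ is a scalar up to $o(1)$ as $y\to\infty$. Then (4.1) holds.*

*Proof.* By (3.5), the left side of (4.1) is independent of $y$ up to $O(1)$. It is thus within $O(1)$ of an operator supported on $[1,3cs)$. Compress it to the states with all spins up beyond $3cs$, and let $y\to\infty$ at fixed $s$. During the time $s$, such states keep their spins up beyond $y/2$, with an exponentially small error. The hypothesis then shows that the operator is a scalar up to $O(1)$. Its trace is zero, so it is $O(1)$. ∎

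**Proposition 4.1.** *For $\nu$ outside a discrete set, the following charges are conserved by the boundary:*

*(i) $X(\nu)+X(-\nu)$, where $X$ is the charge of $W_n$ or $P_n$;*

*(ii) the entries of $Y(\bar u)^\dagger\,\mathsf K(u)+\mathsf K(u)\,Y(u)$, where $\mathsf K$ is an invertible numerical $2\times2$ matrix.*

*The matrix $\mathsf K$ is diagonal if $h=0$. If $h>0$, it can be taken analytic in $u$. On the line $\varepsilon=\pi/\ell$ it is then proportional to a unitary matrix whose off-diagonal entries have squared modulus $T(\nu)$.*

*Proof of (i).* Put $U=M(-\nu)^{-1}KM(\nu)$ on $[1,y)$. By (2.4), $U\mathbf H_y(\nu)=\mathbf H_y(-\nu)U$, and so
$$[\mathbf H_y,U^{-1}\partial U]=(\partial\mathbf H_y)(\nu)+U^{-1}(\partial\mathbf H_y)(-\nu)\,U.$$
The proof of Proposition 3.1, applied to the product of the modules at $-\nu$ and $\nu$, gives $-iU^{-1}\partial U=X(\nu)+X(-\nu)+O(1)$. Let $\Lambda_y$ be the expectation of this operator in the highest weight vector.

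On the highest weight vector with spins $y-1$ and $y$ up, $G_y$ and $\partial G_y$ act as scalars. Suppose the spins beyond $y/2$ are up. By the relaxation described in Section 3.2, $U$ then maps the state back into this subspace, up to an exponentially small error. The total flux is traceless by Proposition 3.3, so Lemma 4.1 applies.

*Proof of (ii).* We first study $K$ on the module of dimension $\ell+1$, for $h>0$. In this computation $\gamma$ stands for $\gamma+\alpha/\ell$. We set $\varphi=u-\gamma/2$, so that the reflection is $\varphi\to-\varphi$. Define
$$\mathcal A_\pm=(\sin\gamma\pm ih_z)\,e^{\pm i(2\theta-\alpha)}+h\,e^{\pm i(\theta-\frac\alpha2+\varphi-\frac\gamma2)}E+h\,e^{\pm i(\theta-\frac\alpha2-\varphi+\frac\gamma2)}F .$$
Multiplying out the matrices gives, up to scalars even in $\varphi$,
$$2i\,\mathsf d\,\mathcal N_{\uparrow\uparrow}=e^{-i\gamma}\mathcal A_+-e^{i\gamma}\mathcal A_-,\qquad-2i\,\mathsf d\,\mathcal N_{\downarrow\downarrow}=e^{i\gamma}\mathcal A_+-e^{-i\gamma}\mathcal A_- .$$
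Hence $K\mathcal A_\pm(\varphi)=\mathcal A_\pm(-\varphi)K$. (For $\gamma=\pi/2$ this follows by continuity in $\alpha$.)

The vector $\sum_kz^k|k\gamma\rangle$, which is a fused Vertex-IRF vector, is an eigenvector of $\mathcal A_+$ for
$$z=i\,e^{\pm\xi}\,e^{i(\varphi+\frac\alpha2-\frac\gamma2)}.$$
Its eigenvalue $h\cosh(\xi\pm i\alpha)$ does not depend on $\varphi$. For $\mathcal A_-$ one changes $i$ into $-i$ and $\xi$ into $\bar\xi$. For small $\alpha\ne0$, these tridiagonal matrices have one-dimensional eigenspaces. So $K$ maps each of the four vectors to a multiple of the same vector at $-\varphi$, and this persists at $\alpha=0$.

At $\alpha=0$, the extreme rows of $\mathcal A_+$ are those of $h\cosh\xi$ times the identity. The extreme rows of $K$ are therefore left eigenvectors of $\mathcal A_+$ with this eigenvalue. Reading the eigenvalue equation in the columns $0,1,\dots,\ell-2$ in turn shows that their non-extreme entries vanish. The extreme block $K_e$ of $K$ is thus invertible. For $h=0$ both conclusions are immediate, since $K$ is diagonal.

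Put $\Phi=e^{i\ell\varphi}$ and $p_\pm=i^{\ell-m}e^{\pm\ell\xi}$. Up to factors, $K_e$ maps
$$(1,p_\pm\Phi)\mapsto(1,p_\pm/\Phi),\qquad(1,\bar p_\pm/\Phi)\mapsto(1,\bar p_\pm\Phi).$$
With $p=p_++p_-$ and $\varsigma=(-1)^{\ell-m}$, these conditions give
$$K_e\propto\begin{pmatrix}p/\Phi-\bar p\,\Phi&\Phi^2-\Phi^{-2}\\-\varsigma(\Phi^2-\Phi^{-2})&p\,\Phi-\bar p/\Phi\end{pmatrix},$$
first for $p_+\ne p_-$, and then for all $h>0$ by continuity. On the line $\varepsilon=\pi/\ell$ we have $\Phi=i^{\ell-m+1}e^{-\ell\nu}$, and this matrix is twice
$$\begin{pmatrix}-i\bar\lambda&\varsigma\sinh2\ell\nu\\-\sinh2\ell\nu&i\varsigma\lambda\end{pmatrix},\qquad\lambda=e^{-\ell\nu}\cosh\ell\xi+e^{\ell\nu}\cosh\ell\bar\xi .$$
It is proportional to a unitary matrix, and $|\lambda|^2+\sinh^22\ell\nu$ is the denominator in (1.1). We set $\mathsf K=\operatorname{diag}(1,D_\ell)\,K_e$.

It remains to prove conservation. Put $U=\widehat{\mathcal M}K\mathcal M$ on $[1,y)$. By Proposition 3.2 (i) and (3.4), the extreme block of $\partial_\alpha U$ at $\alpha=0$, multiplied by $\operatorname{diag}(1,D_\ell)$, is the charge in (ii) up to $O(1)$.

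By (2.4), $[H,U]=\widehat G_yU-UG_y$, where $\widehat G$ belongs to the reflected module. At $\alpha=0$ the extreme block of $U$ is numerical. The extreme rows of $G_y$ and $\widehat G_y$ are those of one and the same multiple of the identity. On differentiating in $\alpha$, we find that the extreme block of $[H,\partial_\alpha U]$ is linear in the entries of $U$ and in the entries of $\partial_\alpha U$ outside the extreme block. Its coefficients are supported near $y$.

Compressing one more site to an up spin acts on $U$ by
$$O\mapsto\mathcal L_{\uparrow\uparrow}O\mathcal L_{\uparrow\uparrow}+\mathcal L_{\uparrow\downarrow}O\mathcal L_{\downarrow\uparrow}.$$
At $\alpha=0$ this map acts by signs on the extreme block and preserves the span of the other entries. On that span it is triangular, with eigenvalues $\sin(u-j\gamma)\sin(u-k\gamma)/\sin^2u$ of modulus less than one. After $y/2$ up spins, all the entries just listed are therefore scalars, up to exponentially small errors. Lemma 4.1 concludes the proof. ∎

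## 5 The Euler limit

### 5.1 Height operators

Let $\tau\to\infty$ be the macroscopic scale. Fix $x_*>3c$, put $x_N=x_*+3c$, and let $N\approx\tau x_N$. For $x\le\tau x_*$ and $t\le\tau$, the *height* of a unitary family is
$$\Theta(x,t)=\operatorname{tr}_V\big[e^{it\mathbf H_N}\mathcal X[x,N)e^{-it\mathbf H_N}-\mathcal J_N^N(t)\big].$$
By (3.6) and Proposition 3.3, its increments are
$$\begin{aligned}\Theta(x,t)-\Theta(y,t)&=\operatorname{tr}_V\,e^{it\mathbf H_N}M[y,N)^{-1}\mathcal X[x,y)M[y,N)\,e^{-it\mathbf H_N}=X[x,y)(t)+O(1),\\ \Theta(x,t+s)-\Theta(x,t)&=-\operatorname{tr}_V\,e^{it\mathbf H_N}\mathcal J_x^N(s)\,e^{-it\mathbf H_N}=J_x(s)(t)+O(1),\end{aligned}\tag{5.1}$$
the last equality holding for $x>cs$. If $O$ is supported to the left of $y$, then $\Theta(y,t)$ commutes with $O(t)$ up to an error exponentially small in $\tau$.

Fix any sequence $\tau\to\infty$ and a free ultrafilter on it. We work in the C\*-algebra of bounded sequences, modulo those whose norm tends to zero along the ultrafilter. The state $\omega$ induces a state on this algebra, with GNS vector $\Omega$.

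We still write $\Theta(x,t)$ for the class of $\Theta(\tau x,\tau t)/\tau$, where now $0\le x\le x_*$ and $0\le t\le1$. It is Lipschitz in norm, with a constant controlled by $\|\partial L\|$ and $\|\partial G\|$. Letting $s\to\infty$ in (5.1) shows that it depends linearly on the pair $(X,J)$. This defines heights for the entries of $Y$. If a charge is conserved by the boundary, its height at $x=0$ does not depend on $t$.

Let $\Theta^0$ denote the heights for $H^0$. The following three properties hold.

**(E1)** At fixed $t$, the differences $\Theta(x,t)-\Theta(y,t)$ of all the charges generate a commutative algebra $\mathcal C_t$. This algebra commutes with every $\Theta(x_*,t)$.

**(E2)** $\Theta=\Theta^0$ at $t=0$, and also at $x=x_*$ by the Lieb–Robinson bound.

**(E3)** $\Theta^0(x,t)\Omega=\big(q\,(x_N-x)+j\,t\big)\Omega$, where
$$q=\lim_{R\to\infty}\frac{\bar\omega(X[1,1+R))}{R},\qquad j=\lim_{s\to\infty}\frac{\bar\omega(J(s))}{s}\tag{5.2}$$
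are the mean density and the mean current of the charge.

For (E3), the spatial differences are given by (H1) and (H2). Hence $(\Theta^0(x,t)-\Theta^0(x,0))\Omega$ is independent of $x$. Averaging (5.1) over $x$ shows that it equals $t\,\bar\omega(J(s))\Omega/s+O(1/s)$. This also proves that the limit $j$ exists.

It follows that all heights at time $t$ act on $\mathcal C_t\Omega$ as multiplication operators. We may thus regard them as random Lipschitz functions of $x$. We never assume that heights at different times commute.

### 5.2 The transport relation

**Proposition 5.1.** *Let $L_k\to S_1\oplus S_2$ be one of the limits of Lemma 2.1, and fix $\nu\neq0$. Put $A=\Theta_{S_2}-\Theta_{S_1}$ and $B_k=\Theta_{L_k}-\Theta_{S_1}$. Then, for every polynomial $f$ and around every rectangle,*
$$\oint dB_k\;f(A)\longrightarrow0\quad\text{in norm as }k\to\infty.\tag{5.3}$$
*At fixed $t$, $A$ is monotone in $x$, in a direction independent of $\nu$. Both $B_k$ and $A-B_k$ are monotone in this direction, up to errors tending to zero as $k\to\infty$.*

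*Proof.* We return to microscopic variables. Fix $s$, put $R=s^2$, and consider a cell $[x,x+R]\times[t,t+s]$. Let $z=x+R+cs$ and
$$\pi(O)=e^{it\mathbf H_N}M[z,N)^{-1}\,O\,M[z,N)\,e^{-it\mathbf H_N}.$$
By (5.1), the increment of a height between two corners is $\operatorname{tr}_V\pi(O)$. Here $O$ is a signed sum of $\mathcal J_x^z$, $\mathcal J_{x+R}^z$ and $M[x+R,z)^{-1}\mathcal X[x,x+R)M[x+R,z)$.

For $k$ large, depending on $s$ but not on $\tau$, the operator $O$ for $L_k$ is within distance $1$ of that for $S_1\oplus S_2$. Propositions 3.1 and 3.3, applied to $S_1$ and $S_2$, then give
$$O=a_1+(a_2-a_1)\Pi+O(1).$$
In this formula $\Pi$ projects on $S_2$, and $a_i$ is the spin operator, supported to the left of $z$, which represents the increment of $\Theta_{S_i}$. Moreover $\pi(a_i)=a_i(t)+o(1)$. On every edge of the cell we therefore have
$$\nabla B_k=\nabla A\;p+O(1),\qquad p=\operatorname{tr}_V\pi(\Pi),\qquad0\le p\le1,\tag{5.4}$$
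with a constant independent of $s$ and $k$. The operator $p$ is the same for the four edges, and it commutes with the $a_i(t)$ up to $o(1)$. Together with Proposition 3.4, this proves the monotonicity statements.

To each oriented edge we assign the mean of $f(A/\tau)$ at its two ends, multiplied on the right by $\nabla B_k$. Let $A_0$ be the value of $A$ at $(x,t)$. Up to $O(1)$, the values of $A-A_0$ at the four corners are
$$d_0=0,\qquad d_1=-X,\qquad d_2=-X+J_{x+R},\qquad d_3=J_x,$$
where $X=X[x,x+R)$ and $J$ are the charge and the flux of $A$, evolved to time $t$.

The commutators $[A_0,d_i]$ are bounded independently of $\tau$, so $f$ can be expanded to first order. Using $\sum\nabla B_k=0$ and (5.4), the sum around the cell is
$$\frac{f'(A_0/\tau)}{2\tau}\sum_{i\bmod4}(d_i+d_{i+1})(d_{i+1}-d_i)\,p+O\Big(\frac R\tau\Big)=\frac{f'(A_0/\tau)}{2\tau}\sum_{i\bmod 4}[d_i,d_{i+1}]\,p+O\Big(\frac R\tau\Big).$$
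Each flux has norm $O(s)$ and a support of length $O(s)$. By (3.1), the commutators are $O(s^2)=O(R)$.

A macroscopic rectangle contains $O(\tau^2/Rs)$ cells, and the contributions of interior edges cancel. After division by $\tau$, the contour sum is $O(1/s)$. We let $\tau$, $k$ and $s$ tend to infinity in this order, and take adjoints. Rectangles touching $x=0$ are obtained by continuity. ∎

### 5.3 The charges that are not affected by the quench

For $n<\ell$, let $\Theta_n(\nu,\kappa)$ be half the height of $P_n(\nu,\kappa)$. For $|\kappa|<\kappa_\ell=\pi/2\ell$, let $\Theta_\ell(\nu,\kappa)$ be the height of $\operatorname{Re}(Y^{00}+Y^{\ell\ell})$ at $\varepsilon=2\kappa$. The latter is the mean over $\zeta=\pm1$ of the heights of $C_g$. In all cases $\Theta_n(\nu,0)$ is the height of $W_n(\nu)$.

By Proposition 4.1, the sum $\Theta_n(\nu,\kappa)+\Theta_n(-\nu,\kappa)$ is constant in time at $x=0$, for generic $\nu$. For $n=\ell$, one sees this by multiplying the charge (ii) by $\mathsf K^{-1}$ and taking the matrix trace.

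**Proposition 5.2.** *One has $\Theta_n\Omega=\Theta_n^0\Omega$ for all $n$, $x$, $t$, $\kappa$ and $\nu\neq 0$.*

*Proof.* Fix $t$, $n\ge2$ and a generic $\nu$. Take $A$ and $B_k$ from Proposition 5.1. For $n=\ell$, take the mean of $B_k$ over $\zeta=\pm1$, at either edge of the strip.

The sum $A(0,t';\nu)+A(0,t';-\nu)$ does not depend on $t'$. It acts on $\mathcal C_{t'}\Omega$ as a number $s_A$, which is the same for both evolutions. We unfold $A$ to $[-x_*,x_*]$ by setting
$$\tilde A(x)=A(x,t;\nu),\qquad\tilde A(-x)=s_A-A(x,t;-\nu)\qquad(x\ge0),$$
and we unfold $B_k$ in the same way.

Apply (5.3) to $\Omega$ on the rectangle $[0,x_*]\times[0,t]$, with $f$ at $\nu$ and with $f(s_A-\cdot)$ at $-\nu$, and add the two relations. The two sides $x=0$ cancel. By (E2) and (E3), the sides $t'=0$ and $x=x_*$ contribute equally for the two evolutions. Therefore, in mean square,
$$\int f(\tilde A)\,d\tilde B_k-\int f(\tilde A^0)\,d\tilde B_k^0\longrightarrow0.\tag{5.5}$$

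In each realisation, $\Theta_n-\Theta_n^0$ is harmonic in $(\nu,\kappa)$ by Propositions 3.1 and 3.2, and bounded by Lemma 2.1. By the theorems of Fatou and Fubini, almost surely and for almost every $\nu$, we may pass to the limit in (5.5).

By the monotonicity statements, the limits have the form $\tilde B=\phi(\tilde A)$ and $\tilde B^0=\phi^0(\tilde A^0)$, with $\phi$ and $\phi^0$ non-decreasing and 1-Lipschitz. The values at $\pm x_*$ agree for the two evolutions, and $f$ is arbitrary. Hence $\phi=\phi^0$, and
$$\tilde B-\tilde B^0=p\,(\tilde A-\tilde A^0)\qquad\text{with }0\le p\le1.$$
In other words, at the edge of the strip the deviation from equilibrium is a convex combination of the deviations of $\Theta_{S_1}$ and $\Theta_{S_2}$.

Let $\mu_n=\sup_{x,\nu,\kappa}|\Theta_n-\Theta_n^0|$, so that $\mu_1=0$. The maximum principle gives, almost surely,
$$2\mu_n\le\max(2\mu_{n'},\ \mu_{n+n'}+\mu_{n-n'})\quad(2\le n<\ell),\qquad\mu_\ell\le\max(\mu_{\ell_+},\mu_{\ell_-}).$$
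Choose $n$ maximising $\mu_n/\sqrt n$. The square root is strictly increasing and strictly concave, so these inequalities force the maximum to be zero. ∎

## 6 Spin current and magnetisation profile

### 6.1 General initial states

Let $q_A(\nu)$ and $j_A(\nu)$ be the mean density and current (5.2) of $X_{\ell_+}(\nu)-X_{\ell_-}(\nu)$. The mean density of $\operatorname{Re}Y^z$ is a bounded harmonic function of $u$. Let $r(\nu)$ be its limit as $\varepsilon\to\pi/\ell$, which exists almost everywhere. We define
$$\rho(\nu)=-\frac{2\ell}\pi\,r(\nu),\qquad v(\nu)=\frac{j_A(\nu)}{q_A(\nu)},\tag{6.1}$$
with $v=0$ where $q_A=0$. Proposition 5.1 gives $|\rho|\le C|q_A|$. Moreover $|q_A|\le Ce^{-|\nu|}$, since $\partial_\nu L$ obeys this bound.

**Theorem 6.1.** *Let $\gamma=\pi m/\ell$, let $h>0$ and $h_z\in\mathbb R$, and let $\omega$ satisfy (H1) and (H2). Then $\int\rho\,d\nu$ is the mean magnetisation $\mathsf m$ of the initial state. For every $x\ge0$, in mean square with respect to $\omega$,*
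$$\lim_{t\to\infty}\frac1t\sum_{j>xt}\big[\sigma_j^z(t)-(\sigma_j^z)^0(t)\big]=-2\int_{\mathbb R}T(\nu)\,\rho(\nu)\,\big(v(\nu)-x\big)_+\,d\nu,\tag{6.2}$$
*with $T$ given by (1.1). The coarse-grained magnetisation on the ray $j/t=x$ is thus $\mathsf m-2\int_{v>x}T\rho\,d\nu$. The transverse magnetisation at the boundary satisfies, in mean square,*
$$\lim_{t\to\infty}\frac ht\int_0^t\sigma_1^y(s)\,ds=-\mathcal I,\qquad\mathcal I=\int_{v>0}T\rho\,v\,d\nu.\tag{6.3}$$

*Proof.* Let $\mathsf B_k$ be the traceless part of the matrix of heights of $\operatorname{Re}Y$, at $\varepsilon=\varepsilon_k\to\pi/\ell$. Its entries are linear combinations of differences of the $B_k$ attached to the families $C_g$.

Fix a generic $\nu$ and a vector $\Psi$. By the Arzelà–Ascoli theorem, along a subsequence, $\langle\Psi,\mathsf B_k\Omega\rangle$ converges at $\pm\nu$ to a Lipschitz matrix function $\mathsf b(x,t)$. The same holds for $H^0$. By (E3) and rotation invariance, the limit for $H^0$ has the form
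$$\mathsf b^0(x,t)=\langle\Psi,\Omega\rangle\,\big(r\,(x_N-x)+\mathsf j\,t\big)\,\mathsf s,\qquad\mathsf s=\operatorname{diag}(1,-1),$$
for some number $\mathsf j(\nu)$. The difference $\mathsf b-\mathsf b^0$ vanishes at $t=0$ and at $x=x_*$.

*Propagation.* By Proposition 5.2, $A(x,t)\Omega=(q_A(x_N-x)+j_At)\Omega$ everywhere. Relation (5.3) with $f(A)=A$ then gives
$$q_A\,\partial_t\mathsf b+j_A\,\partial_x\mathsf b=0,$$
and likewise for $\mathsf b^0$. If $q_A\ne0$, both are functions of $x-vt$, and $\mathsf j=vr$. If $q_A=0$, both are independent of $x$, by monotonicity. In particular, $\mathsf b=\mathsf b^0$ whenever $v\le0$.

*Reflection.* Suppose $v(\nu)>0$. The function $j_A$ is odd by Proposition 4.1 (i), and $q_A$ does not change sign. Hence $v(-\nu)\le0$, and $\mathsf b=\mathsf b^0$ at $-\nu$.

Let $\mathsf F(u)$ be the increment of the height of $Y(u)$ at $x=0$, between the times $0$ and $t$. Proposition 4.1 (ii) gives
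$$\mathsf F(u)=-\mathsf K^{-1}\,\mathsf F(\bar u)^\dagger\,\mathsf K.$$
Put $\delta=\pi/\ell-\varepsilon$. Up to a factor, $\mathsf K$ is within $O(\delta)$ of a unitary matrix. Also $\|\mathsf F\|=O(\delta^{-1/2})$, because the $\varepsilon$-derivatives of the link amplitudes have this order. We may therefore take self-adjoint parts in the limit.

For $H^0$, $\mathsf K$ is diagonal, and we obtain $\mathsf j(-\nu)=-\mathsf j(\nu)$. For $H$, we obtain
$$\mathsf b(0,t;\nu)-\mathsf b(0,0;\nu)=\langle\Psi,\Omega\rangle\,v\,r\,t\;\mathsf K^{-1}\mathsf s\,\mathsf K .$$
The component of $\mathsf K^{-1}\mathsf s\mathsf K$ along $\mathsf s$ is $1-2T$. Thus, for almost every $\nu$, the component of $\mathsf b-\mathsf b^0$ along $\mathsf s$ is
$$-2\,\langle\Psi,\Omega\rangle\,T\,r\,(vt-x)_+ .\tag{6.4}$$

*Return to the magnetisation.* Let $f(u)$ be analytic for $0\le\operatorname{Re}u-\frac\pi2<\frac\pi{2\ell}$. Suppose that its real part is bounded, vanishes on the left edge, and has an integrable boundary value $f_0$ on the right edge. The Poisson formula reads
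$$f(u)=\frac\ell\pi\int f_0(\nu)\tan\ell\big(u-\tfrac\pi2-i\nu\big)\,d\nu+\text{const},$$
and so
$$f(\tfrac\pi2+i\infty)-f(\tfrac\pi2-i\infty)=\frac{2i\ell}\pi\int f_0\,d\nu.$$
For $Y^z$, the left side is $-i\sum\sigma^z_j$, by Proposition 3.2 (iii).

Applied to the mean density of $Y^z$, this gives $\int\rho\,d\nu=\mathsf m$. Next, apply it to $\langle\Psi,(\Theta-\Theta^0)(x,1)\Omega\rangle$, where $\Theta$ is the height of $Y^z$ and $\Psi=O\Omega$ with $O\in\mathcal C_1$ self-adjoint. By (E2), this function involves only spatial differences, so it is analytic in $u$. The boundary value of its real part is (6.4).

Such vectors $\Psi$ are total in $\mathcal C_1\Omega$. We obtain (6.2) in mean square along the ultrafilter, with $t=\tau$. The sequence and the ultrafilter were arbitrary, so the full limit exists.

Finally, $H^0$ conserves $\sum\sigma_j^z$, whereas $i[H,\sum\sigma_j^z]=2h\sigma_1^y$. Hence (6.3) is the case $x=0$ of (6.2). ∎

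*Remark 1.* The off-diagonal entries of $Y$ change the number of down spins by $\ell$. In the quasiparticle language, $T$ is thus the probability of a reflection that reverses $\ell$ spins at once. It is the lattice counterpart of the dressed scattering probability of [11].

### 6.2 Polarised and infinite temperature states

**Corollary 6.1.** *Let $\omega$ be the product state with one-site density matrix $\frac12(1+\mathsf m\sigma^z)$, where $0<|\mathsf m|\le1$. Then*
$$\rho(\nu)=\frac{\mathsf m\,\ell}\pi\,\frac{\sin\frac\pi\ell}{\cosh2\nu+\cos\frac\pi\ell},\qquad v(\nu)=\frac{4\sin\gamma\,\sinh2\nu}{\cosh2\nu+\cos\frac\pi\ell},$$
*and therefore*
$$\mathcal I=\frac{4\,\mathsf m\,\ell}\pi\,\sin\gamma\,\sin\frac\pi\ell\int_0^\infty\frac{T(\nu)\,\sinh2\nu}{\big(\cosh2\nu+\cos\frac\pi\ell\big)^2}\,d\nu.\tag{6.5}$$
*For almost every field $(h,h_z)$, this function of $\gamma\in\pi\mathbb Q\cap(0,\pi)$ is discontinuous at every point.*

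*Proof.* The operators $\sigma^\pm$ have zero mean. The mean density of $Y^z$ is thus $\frac{\mathsf m}2\cot u$, which gives $\rho$.

Extend $\omega$ to the auxiliary space $W_{\ell_\pm}$ by the diagonal state with the same chemical potential. The extended state commutes with $L$ and with $\mathbf H_x$. Propositions 3.1 and 3.3 then give
$$q=\langle L^{-1}L'\rangle,\qquad j=\partial_\nu\langle G\rangle=-2\sin\gamma\;\partial_\nu q.$$
The diagonal entries of $L^{-1}L'$ are $\sin(2\theta-\varepsilon)/2\mathsf d$ and $-\sin(2\theta+2\gamma-\varepsilon)/2\mathsf d$. Hence $q_A$ is a multiple of $1/(\cosh2\nu+\cos\frac\pi\ell)$. It is non-zero because $\rho\ne0$. This gives $v$ and (6.5).

As $\ell\to\infty$, $T$ tends almost everywhere to the indicator function of $|\nu|>\psi$. Along rational points tending to $\gamma$ with growing denominators, dominated convergence therefore gives
$$\mathcal I\longrightarrow\frac{\mathsf m\,\sin\gamma}{\cosh^2\psi}.\tag{6.6}$$
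At fixed rational $\gamma/\pi$ and fixed $\psi$, (6.5) is strictly monotone in $\cos2\ell\chi$, whereas (6.6) does not depend on $\chi$. The two values thus agree only on a null set of fields. A countable union of null sets is null. ∎

*Remark 2.* Two limits can be checked independently. For $\ell=2$, $T$ is the Andreev reflection probability of the free fermion chain, at momentum $k$ with $\tan k=\sinh2\nu$. For $h\to0$ and any $\ell$, (6.5) gives $\mathcal I\sim\mathsf m\,h^2\sin\gamma/(\sin^2\gamma+h_z^2)$. At $\mathsf m=1$ this is the golden rule rate for the emission of one magnon.

## 7 Conclusion

We have determined the large scale evolution of the magnetisation in the critical XXZ chain after a quench from a longitudinal to an arbitrary non-longitudinal boundary field, at every root of unity. On the Euler scale, the higher spin charges do not feel the quench (Proposition 5.2). The charges $Y$ are rotated at the boundary by an explicit matrix (Proposition 4.1) and then travel at the equilibrium velocity. This yields the Landauer formula of Theorem 6.1.

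Three questions remain open here. We have not treated irrational $\gamma/\pi$, for which (6.6) is the natural conjecture in product states. At finite temperature, $\rho$ and $v$ are defined by (6.1) as equilibrium quantities, and we have not identified them with the solution of the thermodynamic Bethe equations. Finally, our method gives a law of large numbers and not the fluctuations of the current, which should reveal the charge $\ell$ of Remark 1.
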